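\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\g}{\mathfrak g}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\retr}{Re\,tr}
\allowdisplaybreaks

\begin{document}

\title[The stochastic Yang--Mills equation in four dimensions]{The stochastic Yang--Mills equation in four dimensions: existence, non-uniqueness, non-unique ergodicity, loss of universality}
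\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Yang--Mills Langevin equation
$$\partial_tA=-D_A^*F_A+\xi$$
on $\R^d$ and $\T^d$, with a compact semisimple structure group and a space-time white noise $\xi$. It is critical for $d=4$ and supercritical for $d>4$. For every $d\geq3$ and every continuous initial connection, we construct by convex integration infinitely many global probabilistically strong solutions which are $1/2$-H\"older continuous in space. No solution has a larger H\"older exponent. The drift contains no counterterm. It is the limit of the mollified drifts for every mollifier, and it is also the continuum limit of the negative gradient of the Wilson action. On $\R^4$ we obtain infinitely many non-Gaussian stationary solutions which are Euclidean invariant, have a finite range of dependence and are distinguished by Wilson loops.

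We then show that the universality of renormalized approximations, known for $d\leq3$, fails for all $d\geq4$. Every adapted field with the symmetries of the noise is a limit of classical solutions with a mass counterterm, driven by symmetric approximations of $\xi$ that satisfy a uniform spectral gap inequality. Analogous results hold for the $\Phi^4_d$ model, $d\geq4$, where the sharp threshold is $L^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G\subset U(N)$ be a compact Lie group with semisimple Lie algebra $\g$, and let $M$ be $\R^d$ or $\T^d=(\R/2\pi\mathbb Z)^d$, $d\geq3$. The subject of this paper is the stochastic Yang--Mills equation
\begin{equation}\label{eq:sym}
\begin{aligned}
\partial_tA&=\cY(A)+\xi,\\
\cY(A)_i&=\partial_jF_{ji}+[A_j,F_{ji}]+\nu\big(\partial_i\partial_jA_j+[A_i,\partial_jA_j]\big),\\
F_{ij}&=\partial_iA_j-\partial_jA_i+[A_i,A_j].
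\end{aligned}
\end{equation}
The unknown is a connection $A(t):M\to\g^d$, the force $\xi$ is a $\g^d$-valued space-time white noise, and repeated indices are summed. For $\nu=0$ we have $\cY(A)=-D_A^*F_A$, and \eqref{eq:sym} is the equation proposed by Parisi and Wu \cite{PW81} for the quantization of gauge fields. For $\nu=1$ it includes the DeTurck term, which makes it parabolic. We treat both cases. A positive coupling constant in front of $\xi$ would change nothing below.

The field $\eps^{d/2-1}A(\eps^2t,\eps x)$ formally solves the same equation with the Lie bracket multiplied by $\eps^{2-d/2}$. In the terminology of \cite{Hai14}, the problem is therefore subcritical for $d<4$, critical for $d=4$ and supercritical for $d>4$. The critical case is the physical one, and its formal invariant measure is the object of the Yang--Mills problem \cite{JW06}.

\subsection{Critical and supercritical singular SPDEs}

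Regularity structures \cite{Hai14,BHZ19,BCCH21} and paracontrolled calculus \cite{GIP15} provide local solutions to subcritical equations. For \eqref{eq:sym} these were constructed by Chandra, Chevyrev, Hairer and Shen in dimensions two and three \cite{CCHS22,CCHS24}. For the connection with the Yang--Mills and Yang--Mills--Higgs measures in dimension two, see \cite{CS23,BCHZ26}.

Subcritical solutions are universal. Suppose that white noise is approximated by centered stationary noises, Gaussian or not, which obey a uniform spectral gap inequality. Then the renormalized models converge to a limit which does not depend on the approximation \cite{HS24,BH23}. This approach originates in \cite{LOTT24}.

In the critical dimension there is no general theory. The available results concern particular models. They typically use a coupling which vanishes with the regularization, as for the stochastic heat flow \cite{CSZ23} and the four-dimensional Anderson model \cite{DS26}, or an explicit Gaussian invariant measure \cite{GJ13}. To our knowledge, two basic questions on \eqref{eq:sym} were open for $d\geq4$. Does the equation have solutions at fixed coupling? Does universality persist? We answer the first positively, in the sense of Definition~\ref{d:sol}, and the second negatively.

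\subsection{Convex integration}

Hofmanov\'a, Zhu and Zhu \cite{HZZ22} discovered that convex integration, in the form introduced to fluid dynamics in \cite{DS09}, is insensitive to subcriticality. They constructed infinitely many solutions, and infinitely many ergodic stationary solutions, to the surface quasi-geostrophic equation with critical and supercritical spatial noise. Noise which is also white in time was treated in \cite{HLZZ23}. The paper \cite{HZZ22} singles out four-dimensional Yang--Mills theory as a model to which the method might eventually contribute.

These works take place in a space on which the nonlinearity is continuous. For \eqref{eq:sym} the H\"older spaces with this property have exponent greater than $1/2$, and we shall see that they contain no solution. We work at the exponent $1/2$ itself. The mechanism is visible in the wave
$$w=\lambda^{-1/2}(X\cos\lambda x_1+Y\sin\lambda x_1)\dif x_2,\qquad X,Y\in\g .$$
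It tends to zero uniformly as $\lambda\to\infty$, while $[w_2,\partial_1w_2]=[X,Y]$. This is the area anomaly of rough path theory. Chevyrev \cite{Che22} used the same resonance to prove norm inflation for the Yang--Mills heat flow. Since $[\g,\g]=\g$, such waves can produce an arbitrary force.

Three further ingredients are needed. First, we remove the noise with an auxiliary Gaussian process which is $C^1$ in space and has a very irregular drift. This drift is the initial error of the iteration. Second, we replace plane waves by bounded local functions of the noise. The construction is then adapted and local, and it commutes with all Euclidean motions. Third, the error is small only as a distribution, so the bracket of the perturbation with a translate of its gradient must be \emph{linear} in the error to leading order. This follows from an algebraic cancellation, see \eqref{eq:mean}.

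\subsection{Main results}

For a continuous connection, the only terms in $\cY(A)$ without an obvious meaning are the brackets $[A_j,\partial_mA_l]$. We define them by difference quotients. Write $\tau_yA=A(\cdot+y)$ and $\xi=\partial_tW$. The time interval $I$ is $(0,\infty)$ or $\R$. The word \emph{adapted} always refers to the completed filtration generated by $\xi$ on $I\times M$, so our solutions are probabilistically strong.

\begin{definition}\label{d:sol}
A continuous connection $A$ \emph{carries a current} if $y\mapsto\la[A_j,\tau_yA_l],\varphi\ra$ is differentiable at $y=0$ for all $j,l$ and all test functions $\varphi$. We then define the distributions
$$[A_j,\partial_mA_l]:=\partial_{y_m}\big|_{y=0}[A_j,\tau_yA_l],$$
and with them $\cY(A)$. A \emph{solution} on $I$ is a continuous adapted field such that, almost surely, $A(t)$ carries a current for every $t\in I$, these distributions are continuous in $t$, and
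$$\la A(t)-A(s),\varphi\ra=\int_s^t\la\cY(A(r)),\varphi\ra\dif r+\la W(t)-W(s),\varphi\ra$$
for all $s<t$ in $I$ and all test functions $\varphi$.
\end{definition}

No regularization or counterterm enters this definition. By Lemma~\ref{l:drift}, $\cY(\rho_\eps*A)\to\cY(A)$ for every mollifier $\rho$. For $\nu=0$ the drift is gauge covariant and is the continuum limit of the lattice drift. Moreover, the Wilson loops $\cW_\gamma(A)=\retr\operatorname{hol}_\gamma(A)$ are classically defined for all piecewise smooth loops $\gamma$.

\begin{theorem}\label{t:ivp}
Let $d\geq3$ and let $A_0$ be a continuous connection on $M$.
\begin{enumerate}
\item There are solutions $A\in C((0,\infty);C^{1/2}_{\rm loc})$ which extend continuously to $t=0$ with $A(0)=A_0$. They are dense, for locally uniform convergence in probability, in the set of all continuous adapted fields with initial value $A_0$.
\item Uniqueness in law fails even modulo gauge. For a suitable loop $\gamma$, the expectation $\E\,\cW_\gamma(A(1))$ takes infinitely many values on these solutions.
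\item Let $\alpha>1/2$. For any solution, almost surely, there is no space-time ball on which $A$ is $\alpha$-H\"older continuous in space, uniformly in time.
\end{enumerate}
\end{theorem}

Consider the group generated by the translations of $\R\times M$, the isometries of $M$ and the constant gauge transformations $\Ad_g$. It acts on $\g$-valued one-forms and preserves the law of $\xi$. A field $X=X(\xi)$ is \emph{covariant} if $X(T\xi)=TX(\xi)$ a.s. for each $T$ in this group. It has \emph{range} $r$ if its restriction to any open set $U\subset\R\times M$ is determined by $\xi$ on the $r$-neighborhood of $U$.

\begin{theorem}\label{t:stat}
Let $d\geq3$. There are infinitely many non-Gaussian covariant solutions $A\in C(\R;C^{1/2}_{\rm loc})$ of finite range, with pairwise different values of $\E\,\cW_\gamma(A(0))$ for one fixed loop $\gamma$. They are stationary, Euclidean invariant and mixing, hence ergodic. Their one-time laws solve the stationary Fokker--Planck equation \eqref{eq:fp}.

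Moreover, covariant solutions of finite range are dense among all continuous adapted covariant fields, for locally uniform convergence in probability.
\end{theorem}

These two theorems do not single out the critical dimension. The next one does. It concerns the usual way of solving a singular SPDE, namely by regularization and renormalization. Let $M=\T^d$ and $I=\R$.

\begin{definition}\label{d:adm}
A sequence of smooth adapted covariant fields $\xi_n=\xi_n(\xi)$ is an \emph{admissible approximation} of $\xi$ if $\la\xi_n,\varphi\ra\to\la\xi,\varphi\ra$ in $L^2(\Omega)$ for all space-time test functions $\varphi$, and if for some $\kappa_n\downarrow0$
\begin{equation}\label{eq:adm}
\|\xi_n(\xi+h)-\xi_n(\xi)\|_{L^2(\R;H^{-\kappa_n})}\leq(1+\kappa_n)\|h\|_{L^2}\qquad\text{for all }h\in L^2(\R\times\T^d).
\end{equation}
\end{definition}

Convolutions with nonnegative, causal, spatially radial mollifiers are admissible. By the Gaussian Poincar\'e inequality, an admissible sequence satisfies the spectral gap inequality of white noise, uniformly in $n$, up to an arbitrarily small loss of regularity. For $d\leq3$ this loss is harmless, and all admissible sequences lead to the same renormalized model by \cite{HS24}.

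\begin{theorem}\label{t:univ}
Let $d\geq4$, $\nu=1$ and $s\geq2$. Let $B\in H^{-s}_{\rm loc}(\R\times\T^d)$ be any adapted covariant random distribution. There exist an admissible approximation $\xi_n$ of $\xi$, deterministic linear maps $C_n:\g\to\g$ commuting with $\Ad$, and adapted classical solutions of
\begin{equation}\label{eq:ren}
\partial_tA_n=\cY(A_n)+C_nA_n+\xi_n
\end{equation}
with the following properties. The solution $A_n$ starts at time $-n$ and exists up to time $n$ with probability tending to one, and $A_n\to B$ in probability in $H^{-s}_{\rm loc}$.
\end{theorem}

The counterterm has the same form as in \cite{CCHS22,CCHS24}, and it is a scalar if $\g$ is simple. The possible limits include zero, the stationary massive linear equation, and all the solutions from Theorem~\ref{t:stat} on $\T^d$. Thus subcriticality is a necessary hypothesis in the universality theorem for \eqref{eq:sym}. In Section~\ref{s:phi} we prove versions of the three theorems for the $\Phi^4_d$ model.

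Let us be clear about the scope of these results. We do not construct the Yang--Mills measure. Our solutions are much smoother than the free field, and we claim neither reversibility nor reflection positivity. In dimension three they differ from the solutions of \cite{CCHS24}. The noises in Theorem~\ref{t:univ} are non-Gaussian and, like the initial data, are designed for the target $B$. Nothing is asserted about plain mollification. What the theorems do show is that, in dimension four, the equation together with stationarity, Euclidean symmetry and clustering does not select a quantum field. Approximation under the hypotheses of the subcritical theory does not select one either.

\subsection{Further relevant literature}

Products defined by difference quotients go back to Russo and Vallois \cite{RV93}, and drifts defined as limits of regularized drifts appear in the energy solutions of \cite{GJ13}. Christ \cite{Chr05} introduced the iteration with errors in negative norms and a nonlinearity that is independent of the cutoff. Recent versions, which use the intermittency of \cite{BV19}, are in \cite{ABGN25,Pen26,Rad26}; see also \cite{QZ26} for semilinear waves. Convex integration was first applied to a singular SPDE in \cite{HZZ21}.

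The idea that a small high-frequency shift of the noise can resonate with the noise and change a renormalization constant comes from the support theorems \cite{CF18,HS22}. In Section~\ref{s:univ} we modulate such a shift in space and time, and we show that for $d\geq4$ its contribution to \eqref{eq:adm} is negligible.

\section{Notations and preliminaries}

\subsection{Function spaces}

We give $\g$ the Hilbert--Schmidt inner product and fix an orthonormal basis $(e_a)$. The Casimir operator $\Cas X=[e_a,[X,e_a]]$ commutes with $\Ad$ and satisfies $\la\Cas X,X\ra=\sum_a|[X,e_a]|^2$. It is invertible because $\g$ is semisimple. The ball of radius $k$ about the origin is $\BB_k$, and $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$.

Put $K=7d+24$. Let $I_k=[1/k,k]$ if $I=(0,\infty)$, and $I_k=[-k,k]$ if $I=\R$. We use three classes of adapted fields.
\begin{itemize}
\item $A\in\cA$ if $A$ and $\nabla_xA$ are continuous on $I\times M$ and their suprema over compact sets have all moments.
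\item $X\in\cX$ if $X\in C(I;H^{-K}_{\rm loc})$ and $\E\sup_{t\in I_k}\|X(t)\|_{H^{-K}(\BB_k)}<\infty$ for all $k$.
\item A field is \emph{tame} if it is smooth on $\R\times M$ and each of its derivatives, including the field itself, is bounded by a deterministic constant. If $I=(0,\infty)$ we also require that it vanish for $t\leq t_0$, with a deterministic $t_0>0$.
\end{itemize}
For $A\in\cA$ we define the split current
$$P(A)_{jml}(t,x,y)=[A_j(t,x),\partial_mA_l(t,x+y)],\qquad|y|\leq1.$$
For a time-dependent distribution $X$, possibly depending on $y$, we set
$$\|X\|_k=\E\sup\big\{|\la X(t,\cdot,y),\varphi\ra|:\ t\in I_k,\ |y|\leq1,\ \varphi\in C_c^\infty(\BB_k),\ \|\varphi\|_{C^K}\leq1\big\}.$$

\subsection{The drift}

For a compactly supported finite signed measure $\mathfrak m$ on $\R^d$, put $\mathfrak m^\eps A=\int\tau_{\eps u}A\,\mathfrak m(\mathrm du)$. Let $U^\eps_{ij}(x)$ be the holonomy of $A$ around the square with corner $x$ and sides of length $\eps$ in the directions $i,j$. The Wilson action, averaged over the position of the lattice, is
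$$S_\eps(A)=\eps^{-4}\sum_{i<j}\int_M\retr\big(1-U_{ij}^\eps(x)\big)\dif x.$$
Its derivative $S_\eps'(A)\varphi$ in a compactly supported direction is defined by differentiating the integrand.

\begin{lemma}\label{l:drift}
Suppose that $A$ carries a current.
\begin{enumerate}[(a)]
\item If $\mathfrak n(\R^d)=0$, then in the sense of distributions
$$\eps^{-1}[\mathfrak m^\eps A_j,\mathfrak n^\eps A_l]\to\mathfrak m(\R^d)\Big(\int v_m\,\mathfrak n(\mathrm dv)\Big)[A_j,\partial_mA_l].$$
In particular, $\cY(\rho_\eps*A)\to\cY(A)$ for every $\rho\in C_c^\infty$ with $\int\rho=1$.
\item If $\nu=0$, then $S_\eps'(A)\varphi\to-\la\cY(A),\varphi\ra$ for every test function $\varphi$.
\item For smooth $g:M\to G$, the connection $A^g=\Ad_gA-(\mathrm dg)g^{-1}$ carries a current. If $\nu=0$, then $\cY(A^g)=\Ad_g\cY(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the Banach--Steinhaus theorem, differentiability at $y=0$ holds uniformly on compact sets of test functions. Hence, uniformly for bounded $u,v$,
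$$\la[\tau_{\eps u}A_j,\tau_{\eps v}A_l],\varphi\ra=\la[A_j,A_l],\tau_{-\eps u}\varphi\ra+\eps(v-u)_m\la[A_j,\partial_mA_l],\varphi\ra+o(\eps).$$
Integration against $\mathfrak n(\mathrm dv)$ removes the terms which do not depend on $v$. For mollifiers, take $\mathfrak m=\rho(-u)\dif u$ and $\mathfrak n=(\partial_m\rho)(-v)\dif v$.

(b) Fix $i<j$. The Magnus expansion gives $L:=\log U^\eps_{ij}=L_1+L_2+O(\eps^3)$, where $L_1=\oint A$ and $L_2$ is half the ordered double integral of $[A,A]$ around the square. The remainder is still $O(\eps^3)$ after differentiation in the direction $\varphi$. We have $L_1=\eps\,\mathfrak n_k^\eps A_k$ with fixed measures $\mathfrak n_k$ of mass zero. Since $A$ is continuous, $L=o(\eps)$ and $\eps^{-2}L_2\to[A_i,A_j]$ locally uniformly. The derivative of $L$ is
$$\dot L=\eps^2\Lambda_\eps+O(\eps^3),\qquad\Lambda_\eps=\partial_i\varphi_j-\partial_j\varphi_i+[\mathfrak m_{kl}^\eps A_k,\varphi_l],$$
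with fixed measures $\mathfrak m_{kl}$. Taking $A$ and $\varphi$ constant shows that $\mathfrak m_{kl}(\R^d)[A_k,\varphi_l]=[A_i,\varphi_j]-[A_j,\varphi_i]$.

As $\retr(1-e^L)=\frac12|L|^2+O(|L|^4)$, the derivative of the integrand in $S_\eps$ equals
$$\la\eps^{-1}\mathfrak n_k^\eps A_k+\eps^{-2}L_2,\Lambda_\eps\ra+o(1).$$
By (a), its integral converges to $\la F_{ij},D_i\varphi_j-D_j\varphi_i\ra$, where $D_i=\partial_i+[A_i,\cdot\,]$ and the products are understood as in Definition~\ref{d:sol}. Summing over $i<j$ gives the claim.

(c) Locally uniformly,
$$\tau_yA_l^g=\Ad_g\tau_yA_l+y_m(\partial_m\Ad_g)A_l-\tau_y(\partial_lg\,g^{-1})+o(|y|).$$
In the bracket of this expression with $A_j^g$, the only term with two rough factors and a translation is $\Ad_g[A_j,\tau_yA_l]$. So $A^g$ carries a current. Covariance follows from (b) and the gauge invariance of $S_\eps$.
\end{proof}

\subsection{Probabilistic elements}

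The truncation $\Phi_L(u)=u(1+|u|^2/L^2)^{-1/2}$ on $\g^d$ is smooth, bounded and $1$-Lipschitz, and it commutes with all orthogonal maps. The letter $\varrho$ denotes a smooth probability density on $\R^{1+d}$ which is radial in $x$ and has small support in $\{t>0\}$. Convolution with $\varrho$ preserves adaptedness and covariance.

Fix a nonzero $\psi\in C_c^\infty((0,1)\times\BB_1)$ which is nonnegative and radial in $x$. Put $\psi_{\lambda,\mu}(t,x)=\mu\lambda^d\psi(\mu t,\lambda x)$. Our building block is
\begin{equation}\label{eq:V}
V_{\lambda,\mu}=c_0\,\psi_{\lambda,\mu}*\Phi_1\big((\mu\lambda^d)^{-1/2}\psi_{\lambda,\mu}*\xi\big),\qquad\lambda\geq4,\quad\mu\geq1.
\end{equation}
It is covariant, and its value at $(t,x)$ depends only on the noise in $(t-2/\mu,t)\times(x+\BB_{2/\lambda})$. It obeys the deterministic bounds
\begin{equation}\label{eq:Vbd}
|\partial_t^j\partial_x^\alpha V_{\lambda,\mu}|\leq C_{j,\alpha}\,\mu^j\lambda^{|\alpha|}.
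\end{equation}
On $\R^d$ it has the law of $V_{1,1}(\mu t,\lambda x)$, and on $\T^d$ the same holds locally. This law is invariant under orthogonal maps of the values and, separately, under rotations of $x$. Hence for $|y|\leq2$ the components of $V=V_{\lambda,\mu}$ satisfy
\begin{equation}\label{eq:cov}
\E\,V_j^a(t,x)V_l^b(t,x+y)=\delta_{jl}\delta_{ab}\,c(\lambda y),
\end{equation}
where $c$ is smooth, radial and supported in $\overline\BB_4$. The projection of $V_{1,1}$ to the first Wiener chaos is a nonzero multiple of $\psi*\psi*\xi$, so $\nabla V_{1,1}\neq0$. We can therefore choose $c_0>0$ so that
\begin{equation}\label{eq:c0}
\partial_p\partial_mc(0)=-\delta_{pm}.
\end{equation}

\begin{lemma}\label{l:avg}
Fix $\mu$ and $k$. Let $\Theta$ be a fixed smooth function of finitely many of the quantities $\lambda^{-|\alpha|}\partial_t^j\partial_x^\alpha V_{\lambda,\mu}$, evaluated at $(t,x)$, $(t,x+y)$ and $(t,x+z)$. Then
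$$\lim_{\lambda\to\infty}\E\sup\Big|\int\varphi(x)\,(\Theta-\E\Theta)\dif x\Big|=0,$$
where the supremum is over $|t|\leq k$, $|y|,|z|\leq1$ and $\varphi\in C_c^1(\BB_k)$ with $\|\varphi\|_{C^1}\leq1$.
\end{lemma}

\begin{proof}
By \eqref{eq:Vbd}, $\Theta$ is bounded uniformly in $\lambda$. By the Arzel\`a--Ascoli theorem it is thus enough to treat one $\varphi$. Call the integral $Y(t,y,z)$ and expand $\E Y^{2n}$ as an integral over $x_1,\dots,x_{2n}$. The integrand vanishes unless each set $x_i+\{0,y,z\}$ lies within distance $4/\lambda$ of another one. The points then form at most $n$ clusters, so $\E Y^{2n}\lesssim\lambda^{-dn}$.

The function $Y$ is Lipschitz with constant $O(\lambda)$. A net of mesh $\lambda^{-2}$ in the variables $(t,y,z)$ has $O(\lambda^{4d+2})$ points. Therefore $\E\sup Y^{2n}\lesssim\lambda^{4d+2-dn}+\lambda^{-2n}$, and we take $n=5$.
\end{proof}

The supremum is inside the expectation. The lemma therefore applies to random test functions with deterministic $C^1$ bounds, whether or not they are independent of $V_{\lambda,\mu}$.

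The next lemma provides the process that removes the noise.

\begin{lemma}\label{l:Z}
For $\delta\in(0,1)$ there exist $Z_\delta\in\cA$ and $Z_\delta'\in\cX$ with $\mathrm dZ_\delta=Z_\delta'\dif t+\mathrm dW$. As $\delta\to0$, we have $Z_\delta\to0$ in probability, locally uniformly on $\bar I\times M$. If $I=(0,\infty)$, then $Z_\delta$ is continuous up to $t=0$ and $Z_\delta(0)=0$. If $I=\R$, then both fields are covariant and have finite range.
\end{lemma}

\begin{proof}
Let $\beta=1/(2d+8)$ and $K_0=3/\beta$, so that $K>K_0+d/2$. Choose a radial $\rho\in C_c^\infty(\BB_1)$ with $\hat\rho(p)=1+O(|p|^{K_0})$. Choose $\chi\in C_c^\infty([0,1))$ equal to one near $0$. Put $Q_s=\chi(s/\delta)\rho_{s^\beta}$ for $s>0$, and
$$Z_\delta(t)=\int_{s\in I,\,s<t}Q_{t-s}*\mathrm dW(s),\qquad Z'_\delta(t)=\int_{s\in I,\,s<t}\dot Q_{t-s}*\mathrm dW(s).$$

For $j\leq1$ and $|\alpha|\leq2$ we have $\|\partial_s^j\partial_x^\alpha Q_s\|_{L^2}\lesssim s^{-j-1/4}\mathbf 1_{s<\delta}$, uniformly in $\delta$. It follows that $Z_\delta$ and $\nabla Z_\delta$ have variance $O(\delta^{1/2})$. Their increments over a space-time distance $h\leq1$ have variance $O(\min(h,\delta)^{1/2})$. Kolmogorov's criterion for Gaussian fields now gives the assertions on the regularity and the convergence of $Z_\delta$.

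For $j=1,2$ we have $|\partial_s^j\hat\rho(s^\beta p)|\lesssim s^{3-j}|p|^{K_0}$. Hence $\|\partial_s^jQ_s*\varphi\|_{L^2}\lesssim_\delta\|\varphi\|_{H^{K_0}}$, and
$$\E\la Z_\delta'(t)-Z_\delta'(t'),\varphi\ra^2\lesssim_\delta|t-t'|\,\|\varphi\|_{H^{K_0}}^2.$$
The local embedding of $H^K$ into $H^{K_0}$ is Hilbert--Schmidt, so Kolmogorov's criterion gives $Z'_\delta\in\cX$. Finally, $Q_s*\varphi\to\varphi$ as $s\to0$, and the stochastic Fubini theorem yields $\mathrm dZ_\delta=Z'_\delta\dif t+\mathrm dW$. The statements on covariance and range are clear from the formulas.
\end{proof}

\section{Solutions to the initial value problem}\label{s:ivp}

Lemma~\ref{l:Z} will reduce \eqref{eq:sym} to a random equation
\begin{equation}\label{eq:v}
\partial_tv=\cY(B+v)+f,\qquad B\in\cA,\quad f\in\cX.
\end{equation}
We solve it by an iteration. At step $n$ we have a tame field $v_n$ and an error $q_n\in\cX$ with
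\begin{equation}\label{eq:vn}
\partial_tv_n=\cY(B+v_n)+f+q_n .
\end{equation}
Both choices of $I$ are allowed, since Section~\ref{s:stat} uses the same argument. One step of the iteration is the following proposition, which is proved in Section~\ref{s:it}.

\begin{proposition}\label{p:it}
There is a constant $C$, depending only on $d$, $G$ and $\psi$, with the following property. Given $A\in\cA$, $q\in\cX$, $k\in\mathbb N$ and $\eps>0$, there exists a tame field $w$ such that
\begin{gather}
\sup_t\|w(t)\|_{C^{1/2}(M)}\leq\eps,\label{eq:it1}\\
\|\cY(A+w)-\cY(A)-\partial_tw-q\|_k\leq\eps,\label{eq:it2}\\
\|P(A+w)-P(A)\|_{k'}\leq C\|q\|_{k'}+\eps\qquad\text{for all }k'\leq k.\label{eq:it3}
\end{gather}
If $I=\R$ and $q$ is covariant with range $r\geq3$, then $w$ is covariant with range $r+\eps$.
\end{proposition}

It has the following consequence, proved in Section~\ref{s:lim}.

\begin{theorem}\label{t:forced}
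Let $B\in\cA$, $f\in\cX$ and $\eps>0$. There is an adapted $v\in C(\R;C^{1/2}(M))$ with $\sup_t\|v(t)\|_{C^{1/2}}\leq\eps$ such that $A=B+v$ has the following properties. Almost surely, $A(t)$ carries a current for all $t\in I$, the current is continuous in $t$, and \eqref{eq:v} holds. Moreover, $\|\cY(A)\|_k<\infty$ for all $k$.

If $I=(0,\infty)$, then $v(0)=0$. If $I=\R$ and $B,f$ are covariant with finite range, then so is $v$.
\end{theorem}

\subsection{Proof of Proposition~\ref{p:it}}\label{s:it}

\subsubsection{Mollification}

If $I=(0,\infty)$, first multiply $q$ by a smooth function of time which vanishes near $0$ and equals one on a neighborhood of $I_k$. The field
$$\bar q=\varrho*\Phi_L(\varrho*q)$$
is tame. By dominated convergence, $\|\bar q-q\|_k$ is as small as we wish if the support of $\varrho$ is small and then $L$ is large. Covariance is preserved, and the range grows by an arbitrarily small amount. We may therefore assume that $q$ is tame.

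Fix a small $\sigma>0$ and a deterministic integer $J$ with $|q|\leq J\sigma^2$. We shall cancel the error in $J$ equal portions
$$R=q/J,\qquad|R|\leq\sigma^2 .$$

\subsubsection{Construction of one oscillation}

If $I=\R$, put $\chi=1$ and $\mu=1$. If $I=(0,\infty)$, let $t_0\leq1$ be such that $R=0$ for $t\leq t_0$. Put $\mu=4/t_0$, and take a smooth $\chi(t)\in[0,1]$ which vanishes for $t\leq t_0/2$ and equals one for $t\geq t_0$. In both cases $\chi R=R$, and $\chi V_{\lambda,\mu}$ is adapted.

Write $V=V_{\lambda,\mu}$, $V^{(p)}=\lambda^{-1}\partial_pV$ and $V^{(pm)}=\lambda^{-2}\partial_p\partial_mV$. Since $d-1-\nu>0$, we can define
\begin{equation}\label{eq:w}
\tilde R=\frac{\Cas^{-1}R}{2(d-1-\nu)},\qquad w^\lambda_j=\lambda^{-1/2}\Big(\sigma\chi V_j+\sigma^{-1}[\tilde R_p,V_j^{(p)}]\Big).
\end{equation}
This field is tame. If $I=\R$ and $R$ is covariant with range $r\geq3$, then so is $w^\lambda$. By \eqref{eq:Vbd}, for all sufficiently large $\lambda$,
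\begin{equation}\label{eq:wbd}
|w^\lambda|\leq C\sigma\lambda^{-1/2},\qquad|\nabla w^\lambda|\leq C\sigma\lambda^{1/2},\qquad\partial_tw^\lambda=O(\lambda^{-1/2}).
\end{equation}
Here and in the next step, $C$ is as in the proposition. The symbols $O$ and $o$ refer to $\lambda\to\infty$ with $A,R,\sigma,\mu$ fixed.

\subsubsection{Estimate of the current}

The terms in which $\partial_m$ falls on $\tilde R$ are of lower order, so
$$P(w^\lambda)_{jml}=\Big[\sigma\chi V_j+\sigma^{-1}[\tilde R_p,V_j^{(p)}],\ \tau_y\big(\sigma\chi V_l^{(m)}+\sigma^{-1}[\tilde R_{p'},V_l^{(p'm)}]\big)\Big]+O(\lambda^{-1}).$$
Expand in the basis $(e_a)$. Each term is a product of two components of $V$ or of its rescaled derivatives, multiplied by a coefficient with a deterministic $C^1$ bound. By Lemma~\ref{l:avg}, we may replace each such product by its expectation, with an error $o(1)$ in $\|\cdot\|_k$.

By \eqref{eq:cov}, these expectations are derivatives of $c$ at $\lambda y$. They vanish for $|y|>4/\lambda$, so we may also replace $\tau_y\tilde R$ by $\tilde R$. What remains is $\delta_{jl}$ times
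\begin{equation}\label{eq:mean}
\begin{aligned}
&\sigma^2\chi^2[e_a,e_a]\,\partial_mc+\big([e_a,[\tilde R_p,e_a]]-[[\tilde R_p,e_a],e_a]\big)\,\partial_p\partial_mc\\
&\qquad-\sigma^{-2}\big[[\tilde R_p,e_a],[\tilde R_{p'},e_a]\big]\,\partial_p\partial_{p'}\partial_mc .
\end{aligned}
\end{equation}
The first term is zero. The last term is zero for every $y$, because the bracket is antisymmetric in $(p,p')$ and the derivative of $c$ is symmetric. Only the term linear in $R$ survives.

The mixed term $[w^\lambda_j,\tau_y\partial_mA_l]$ is $O(\lambda^{-1/2})$ in $\|\cdot\|_k$ by \eqref{eq:wbd}. The same holds for $[A_j,\tau_y\partial_mw^\lambda_l]$ after an integration by parts. We have shown that
\begin{equation}\label{eq:P}
\big\|P(A+w^\lambda)_{jml}-P(A)_{jml}-2\delta_{jl}\,(\partial_p\partial_mc)(\lambda y)\Cas\tilde R_p\big\|_k\to0.
\end{equation}
The factor $(\partial_p\partial_mc)(\lambda y)$ is bounded and does not depend on $x$. Hence, for $k'\leq k$,
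\begin{equation}\label{eq:one1}
\|P(A+w^\lambda)-P(A)\|_{k'}\leq C\|R\|_{k'}+o(1).
\end{equation}

\subsubsection{Estimate of the error}

We can write
\begin{equation}\label{eq:Y}
\begin{aligned}
\cY(A)_i={}&\Delta A_i-(1-\nu)\partial_i\partial_jA_j+\partial_j[A_j,A_i]+[A_j,[A_j,A_i]]\\
&+\big(P(A)_{jji}-P(A)_{jij}+\nu P(A)_{ijj}\big)\big|_{y=0}.
\end{aligned}
\end{equation}
When $A$ is replaced by $A+w^\lambda$, the first line changes by $O(\lambda^{-1/2})$ in $\|\cdot\|_k$, since all derivatives can be moved to the test function. By \eqref{eq:P} and \eqref{eq:c0}, the second line changes by
$$-2(1-d+\nu)\Cas\tilde R_i+o(1)=R_i+o(1).$$
Together with \eqref{eq:wbd}, this gives
\begin{equation}\label{eq:one2}
\|\cY(A+w^\lambda)-\cY(A)-\partial_tw^\lambda-R\|_k\to0.
\end{equation}

\subsubsection{Choice of frequencies}

Apply the construction $J$ times, each time adding the new oscillation to $A$. Choose the frequencies successively, with $\lambda_{i+1}\geq2\lambda_i$. Take them so large that \eqref{eq:wbd} holds and the errors in \eqref{eq:one1} and \eqref{eq:one2} are at most $\eps/J$. Then $w=\sum_{i\leq J}w^{\lambda_i}$ satisfies \eqref{eq:it2} and \eqref{eq:it3}. Moreover $|w|\lesssim\sigma$, and
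$$|\tau_yw-w|\lesssim\sigma\sum_i\min\big(\lambda_i^{-1/2},\lambda_i^{1/2}|y|\big)\lesssim\sigma|y|^{1/2},$$
with constants independent of $J$. So \eqref{eq:it1} holds if $\sigma$ was chosen small enough. \qed

\subsection{Proof of Theorem~\ref{t:forced}}\label{s:lim}

Let $v_0=0$ and $A_n=B+v_n$, and define $q_n$ by \eqref{eq:vn}. Apply Proposition~\ref{p:it} to $A_n$ and $q_n$, with $k=n+1$ and with $\eps2^{-n-1}$ in place of $\eps$. Set $v_{n+1}=v_n+w$. Then $v_n$ converges in $C^{1/2}$, uniformly in time, to a field $v$ of norm at most $\eps$. For $n\geq1$ we have
$$\|q_n\|_n\leq\eps2^{-n},\qquad\|P(A_{n+1})-P(A_n)\|_n\leq(C+1)\eps2^{-n}.$$
These bounds are summable. Hence, almost surely and for all test functions $\varphi$ at once, $\la q_n,\varphi\ra\to0$ and $\la P(A_n),\varphi\ra$ converges. The convergence is uniform in $|y|\leq1$ and locally uniform in $t\in I$.

Now $\la P(A_n),\varphi\ra$ is the gradient in $y$ of $\la[A_{n,j},\tau_yA_{n,l}],\varphi\ra$. Therefore $\la[A_j,\tau_yA_l],\varphi\ra$ is of class $C^1$ in $y$ for every $t\in I$, and its gradient is jointly continuous in $(t,y)$. By \eqref{eq:Y}, $\la\cY(A_n),\varphi\ra\to\la\cY(A),\varphi\ra$ locally uniformly in time, and $\|\cY(A)\|_k<\infty$. We can pass to the limit in \eqref{eq:vn}.

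If $I=(0,\infty)$, every $v_n$ vanishes at $t=0$. In the covariant case every $v_n$ is covariant, and the increments of the range are summable. \qed

\subsection{Proof of Theorem~\ref{t:ivp}}

\subsubsection{Existence and density}\label{s:ex}

Let $B$ be continuous and adapted, with $B(0)=A_0$. Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $\rho$ be a spatial mollifier, and let $\varrho_m$ be supported within distance $1/m$ of the origin. The adapted fields
$$B^m(t)=(1-\chi(mt))\,\rho_t*A_0+\chi(mt)\,(\varrho_m*\Phi_m(B))(t)$$
start from $A_0$ and converge to $B$ locally uniformly on $[0,\infty)\times M$. For $t>0$ they are smooth, with deterministic local bounds.

Apply Theorem~\ref{t:forced} to $B^m+Z_\delta$ and $f=-\partial_tB^m-Z'_\delta$. Then $A=B^m+Z_\delta+v$ satisfies $A(0)=A_0$ and
$$\mathrm dA=\big(\partial_tB^m+Z_\delta'+\cY(A)+f\big)\dif t+\mathrm dW=\cY(A)\dif t+\mathrm dW.$$
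It has the stated regularity. It is close to $B$ if $m$ is large and $\delta,\eps$ are small.

\subsubsection{Non-uniqueness}

Take a smooth connection $a$ with nontrivial holonomy around a loop $\gamma$. The numbers $\cW_\gamma(sa)$, $s\in[0,1]$, fill an interval of positive length. The function $\cW_\gamma$ is bounded and continuous for locally uniform convergence. We approximate the deterministic fields $B(t)=(1-t)A_0+tsa$ by solutions. The resulting values of $\E\,\cW_\gamma(A(1))$ come arbitrarily close to every point of that interval.

\subsubsection{Sharpness of the exponent}

We may assume $1/2<\alpha<1$. Suppose that $A(t)$ is bounded in $C^\alpha$ on some space-time ball. The product is bounded from $C^\alpha\times C^{\alpha-1}$ to $C^{\alpha-1}$. By Lemma~\ref{l:drift}(a), $\cY(A(t))$ is then bounded in $C^{\alpha-2}$ on a smaller ball. The equation shows that $W(t)-W(s)$ belongs to $C^{\alpha-2}$ near $x$, for some rational $x$ and $s<t$. For a mollifier $\rho$, this implies
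$$\eps^{d/2}\rho_\eps*(W(t)-W(s))(x)=O(\eps^{d/2+\alpha-2})\to0,$$
because $d\geq3$. The left-hand side is Gaussian with a fixed positive variance, so this event has probability zero. There are only countably many choices of $x,s,t$. \qed

\section{Stationary solutions}\label{s:stat}

From now on $I=\R$. We call a field $X$ \emph{elementary} if it is tame, covariant and of finite range, and if for every space-time derivative $\partial^\alpha$
$$\|\partial^\alpha X(\xi+h)-\partial^\alpha X(\xi)\|_{L^2(\R\times M)}\leq C_\alpha\|h\|_{L^2}.$$
The last property is needed only in Section~\ref{s:univ}.

\begin{lemma}\label{l:elem}
Every adapted covariant $B\in H^{-s}_{\rm loc}(\R\times M)$ is a limit in probability, in this space, of elementary fields. If $B$ is continuous, the convergence can be taken locally uniform.
\end{lemma}

\begin{proof}
First approximate $B$ by $\varrho*X$, where $X=\Phi_L(\varrho*B)$. By covariance, $X(z)=b(\xi(\cdot+z))$ for a bounded function $b$ of the noise at negative times. This function is equivariant under the compact group of those symmetries which fix the origin.

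Approximate $b$ in $L^2(\Omega)$ by $F(\la\xi,\varphi_1\ra,\dots,\la\xi,\varphi_m\ra)$, with $F\in C_b^\infty$ and $\varphi_i\in C_c^\infty(\{t<0\})$. Average this approximation over the compact group. This does not increase the error and yields an equivariant function $b'$. The field $X'(z)=b'(\xi(\cdot+z))$ is bounded, adapted, covariant and of finite range. By Young's inequality, $\|X'(\xi+h)-X'(\xi)\|_{L^2}\lesssim\|h\|_{L^2}$. Hence $\varrho*X'$ is elementary. On every compact set, $\E\sup|\varrho*(X-X')|\lesssim\E|b-b'|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stat}]
Let $B$ be elementary. Apply Theorem~\ref{t:forced} to $B+Z_\delta$ and $f=-\partial_tB-Z_\delta'$. As in Section~\ref{s:ex}, we obtain solutions $A$ arbitrarily close to $B$, and they are covariant with finite range. Together with Lemma~\ref{l:elem}, this proves density.

Covariance implies that the law of $(A,\xi)$ is invariant under time shifts and isometries. If the range is $r$, the restrictions of $(A,\xi)$ to two sets at distance greater than $2r$ are independent. So the time shift is mixing, and on $\R^d$ so are the spatial shifts.

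Let $\pi$ be the law of $A(0)$. Since $\|\cY(A)\|_k<\infty$, It\^o's formula and stationarity give
\begin{equation}\label{eq:fp}
\int\Big(\partial_iF\,\la\cY(A),\varphi_i\ra+\tfrac12\,\partial_i\partial_jF\,\la\varphi_i,\varphi_j\ra\Big)\,\pi(\mathrm dA)=0
\end{equation}
for all test functions $\varphi_1,\dots,\varphi_m$ and all $F\in C_b^2(\R^m)$, evaluated at $(\la A,\varphi_i\ra)_{i\leq m}$.

Finally, consider the targets $sV$, where $V=V_{4,1}$. The continuous function $s\mapsto\E\,\cW_\gamma(sV(0))$ equals $N$ at $s=0$. It is nonconstant for some square $\gamma$. Otherwise $sV(0)$ would be flat for all $s$, so $\mathrm dV=0$, which contradicts \eqref{eq:cov} and \eqref{eq:c0}. For $s\neq0$ the variable $sV(0,0)$ is bounded and not constant, hence not Gaussian. Gaussian laws form a weakly closed set, so all solutions sufficiently close to $sV$ are non-Gaussian. Varying $s$ gives infinitely many values of the Wilson loop expectation.
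\end{proof}

\section{Loss of universality}\label{s:univ}

In this section $d\geq4$, $M=\T^d$ and $\nu=1$, so that
$$\cY(A)=\Delta A+\cN(A),\qquad\cN(A)_i=[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]].$$
We again create a force by the resonance of two oscillations, but now with very different amplitudes. The larger one does not depend on the desired force and lies just below the critical size. The smaller one carries the information on the force. Their effect can be computed by applying the subcritical theory to an auxiliary equation.

\subsection{Results from the subcritical theory}

Consider a semilinear parabolic system which is subcritical for given degrees $|\zeta_l|$ of its noises $\zeta_l$. We use its regularity structure of decorated trees and the BPHZ models of \cite{BHZ19}. Let $H^s_{\rm par}$ denote the parabolic Sobolev spaces. We need two known results.

\smallskip\noindent\textbf{(R1) Stability of models} (\cite[Section 2]{HS24}; see also \cite[Theorem 3]{BH23}). Assume that every tree other than a single noise has degree greater than $-(d+2)/2$. Consider a sequence of centered stationary noises on $\R^{1+d}$ which satisfy, with a uniform constant and for all cylindrical $F$,
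$$\operatorname{Var}F\leq C\sum_l\E\|\partial F/\partial\zeta_l\|^2_{H_{\rm par}^{-s_l}},\qquad\text{where }s_l-\tfrac{d+2}2>|\zeta_l|.$$
If the noises converge in law, then their BPHZ models converge in law to the BPHZ model of the limit.

\smallskip\noindent\textbf{(R2) The solution map} (\cite{Hai14}, \cite[Sections 2 and 5]{BCCH21}). Assume that whenever branches are removed from a tree of the equation, the remaining tree has degree greater than $-2$. Then each periodic admissible model determines a maximal solution. It is the sum of finitely many explicit trees containing noise and of a remainder with a prescribed smooth initial value. The life span is lower semicontinuous in the model. The solution depends continuously on the model, in the parabolic H\"older space given by its degree.

For the BPHZ model of a smooth noise, this solution solves classically the equation with the added counterterm
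\begin{equation}\label{eq:ct}
\sum_{|\tau|<0}\frac{\ell(\tau)}{S(\tau)}\Upsilon[\tau].
\end{equation}
Here $\ell(\tau)$ is the deterministic BPHZ constant and $S(\tau)$ is a symmetry factor. The function $\Upsilon[\tau]$ is the product, over the nodes of $\tau$, of the derivatives of the nonlinearities prescribed by the outgoing edges and the polynomial decorations.

\smallskip
Coefficients depending smoothly on $(t,x)$ are covered by adding $t$, $\cos x_j$ and $\sin x_j$ as unknowns. These solve heat equations without noise and create no trees of negative degree.

We denote by $\cK$ the truncated heat kernel used in the models. We take it causal, radial in $x$ and with small support. It satisfies $(\partial_t-\Delta)\cK=\delta_0+\cK_0$ with $\cK_0\in C_c^\infty$.

\subsection{Proof of Theorem~\ref{t:univ}}

\subsubsection{Reduction}

The fields $\bar\xi=\varrho*\Phi_L(\varrho*\xi)$ are elementary and satisfy $\|\bar\xi(\xi+h)-\bar\xi(\xi)\|_{L^2}\leq\|h\|_{L^2}$. They approximate $\xi$ when the support of $\varrho$ is small and $L$ is large.

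Fix such a $\bar\xi$, an elementary $B$, an integer $n$ and $\kappa\in(0,1/100)$. We shall find smooth adapted covariant fields $X_\lambda$ such that, along a sequence $\lambda\to\infty$:
\begin{enumerate}[(i)]
\item $\|X_\lambda(\xi+h)-X_\lambda(\xi)\|_{L^2(\R;H^{-2\kappa})}\lesssim\lambda^{-\kappa}\|h\|_{L^2}$;
\item equation \eqref{eq:ren}, with the noise $\bar\xi+X_\lambda$ and a suitable $C_\lambda$, has adapted solutions starting at time $-n$ which almost surely exist up to time $n$ for large $\lambda$ and converge to $B$ in $H^{-2}_{\rm loc}((-n,n)\times\T^d)$.
\end{enumerate}
A bounded covariant one-form is centered, because the reflection $x\mapsto-x$ reverses the sign of its mean. So (i) and the Gaussian Poincar\'e inequality give
$$\|\la X_\lambda,\varphi\ra\|_{L^2(\Omega)}\lesssim\lambda^{-\kappa}\|\varphi\|_{L^2(\R;H^1)}.$$
The theorem then follows from Lemma~\ref{l:elem} by a diagonal argument, in which $\kappa\to0$ and $\lambda$ is always chosen last.

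\subsubsection{Construction of the noise}

Put
$$f=\partial_tB-\cY(B),\qquad R=f-\bar\xi,\qquad\tilde R=\frac{\Cas^{-1}R}{2(d-2)}.$$
These fields are elementary and do not depend on $\lambda$. We now use the parabolically scaled block $V=V_{\lambda,\lambda^2}$. The field $\bar V=V+\cK_0*V$ has the same symmetries as $V$. By \eqref{eq:Vbd}--\eqref{eq:c0},
$$\lambda^{-2}\,\E\,\partial_p\bar V_j^a\,\partial_m\bar V_l^b=a_\lambda\,\delta_{pm}\delta_{jl}\delta_{ab},\qquad a_\lambda\to1.$$
Define
\begin{equation}\label{eq:noise}
\zeta=\lambda^{1-\kappa}(\partial_t-\Delta)V,\qquad\eta_p=a_\lambda^{-1}\lambda^{\kappa-3}(\partial_t-\Delta)\partial_pV,\qquad X_\lambda=\zeta+[\tilde R_p,\eta_p].
\end{equation}

\subsubsection{Admissibility}

Write $\delta_hX=X(\xi+h)-X(\xi)$. By \eqref{eq:V} and Young's inequality, for $s\geq0$,
\begin{equation}\label{eq:lip}
\|\delta_h\zeta\|_{H^s_{\rm par}}\lesssim\lambda^{s+3-\kappa-\frac{d+2}2}\|h\|_{L^2},\qquad\|\delta_h\eta\|_{H^s_{\rm par}}\lesssim\lambda^{s+\kappa-\frac{d+2}2}\|h\|_{L^2}.
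\end{equation}
For $s=0$ the first exponent is $2-d/2-\kappa$. It is at most $-\kappa$ precisely when $d\geq4$. This bounds $\delta_h\zeta$ and $[\tilde R_p,\delta_h\eta_p]$ as required in (i).

The remaining term is $[\delta_h\tilde R_p,\eta_p(\xi+h)]$. We have $|\eta_p|\lesssim\lambda^\kappa$, and $\eta_p$ is a spatial derivative of a field of size $O(\lambda^{\kappa-1})$. Since $\tilde R$ is elementary, this term is $O(\lambda^\kappa\|h\|_{L^2})$ in $L^2(\R;L^2)$ and $O(\lambda^{\kappa-1}\|h\|_{L^2})$ in $L^2(\R;H^{-1})$. Interpolation gives (i).

\subsubsection{The auxiliary equation}

Consider
\begin{equation}\label{eq:aux}
(\partial_t-\Delta)A=\cN(A)+f+\zeta+[\tilde R_p,\eta_p].
\end{equation}
We regard $\zeta,\eta$ as the noises and $f,\tilde R$ as smooth coefficients. We assign the degrees
$$|\zeta|=-3+\kappa_1,\qquad|\eta|=-\kappa_2,\qquad\kappa_1<\kappa<\kappa_2<2\kappa_1,$$
with $1,\kappa_1,\kappa_2$ rationally independent. Then $A$ has degree $-1+\kappa_1$, and \eqref{eq:aux} is subcritical.

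Give weight $1$ to $A$ and to each spatial derivative, weight $2$ to $\partial_t$, weight $3$ to $f$ and weight $0$ to $\tilde R$. Every monomial of $\cN(A)+f$ has weight $3$. Let the integer $e(\tau)\geq0$ be the weight of $\Upsilon[\tau]$, and let $n_\zeta,n_\eta$ count the noises in $\tau$. Then
\begin{equation}\label{eq:deg}
|\tau|=-3+e(\tau)+\kappa_1n_\zeta+(3-\kappa_2)n_\eta.
\end{equation}
Indeed, an edge with $j$ derivatives adds $2-j$ to the degree and subtracts $1+j$ from the weight. A node without noise adds $3$ to the weight. A polynomial decoration adds the same amount to both. Finally, there is one edge fewer than there are nodes.

By \eqref{eq:deg}, all trees have degree greater than $-3\geq-(d+2)/2$. Removing a branch leaves a tree of weight at least one, whose degree exceeds $-2$ if it contains a noise. Trees without noise have nonnegative degree. So the assumptions on trees in (R1) and (R2) hold.

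\subsubsection{Convergence}

Define $(\zeta,\eta)$ first on $\R^{1+d}$. These noises are centered and stationary. By \eqref{eq:lip} and the Gaussian Poincar\'e inequality, they satisfy the inequality in (R1), uniformly in $\lambda$, with
$$s_\zeta=\tfrac{d+2}2-3+\kappa,\qquad s_\eta=\tfrac{d+2}2-\kappa.$$
They converge to zero in law, since $\operatorname{Var}\la V,\varphi\ra\lesssim\lambda^{-d-2}\|\varphi\|_{L^2}^2$. By (R1), their BPHZ models converge in probability to the model of the zero noise.

The models are local functions of the noise, and $\cK$ has small support. Hence the periodic noises have the same BPHZ constants, and their models have the same local laws. The convergence therefore holds on $\R\times\T^d$ as well. We pass to a sequence along which it holds almost surely.

Now fix a realization. The coefficients $f,\tilde R$ are then fixed smooth functions, independent of $\lambda$. The continuity in (R2) is a deterministic statement, so the correlation between these coefficients and $(\zeta,\eta)$ plays no role. Start the remainder from $B(-n)$. For the zero model, the solution of \eqref{eq:aux} is $B$, by the definition of $f$. By (R2), the solutions $A_\lambda$ exist up to time $n$ for large $\lambda$ and converge to $B$ as stated in (ii). They are adapted because $\cK$ is causal.

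\subsubsection{Identification of the counterterm}

It remains to compute \eqref{eq:ct}. By \eqref{eq:deg}, a tree of negative degree has $n_\eta\leq1$.

Suppose that $n_\eta=0$. Then $e(\tau)\leq2$. The total contribution of these trees is thus a linear combination of terms of the form $1$, $A$, $A\otimes A$ and $\nabla A$, with deterministic coefficients. Both $\cN$ and the law of $\zeta$ are invariant under signed permutations of the coordinates and under $\Ad G$. This contribution is therefore equivariant under them, as in \cite{CCHS24}. The reflection $x\mapsto-x$ excludes every term but the one linear in $A$. The other symmetries force that term to be $(C_\lambda A_i)_{i\leq d}$, with $C_\lambda$ commuting with $\Ad$.

Suppose that $n_\eta=1$. Then $e(\tau)=0$ and $n_\zeta\leq1$. A tree of weight zero has no polynomial decorations and no leaves without noise, and each of its inner nodes has at least two children. So $\tau$ is either the centered noise $\eta$, which contributes nothing, or one quadratic node with the leaves $\zeta$ and $\eta$. These last trees contribute minus the expected cross term of the quadratic part of $\cN$, evaluated with frozen $\tilde R$ at
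$$U=\cK*\zeta+[\tilde R_p,\cK*\eta_p]=\lambda^{1-\kappa}\bar V+a_\lambda^{-1}\lambda^{\kappa-3}[\tilde R_p,\partial_p\bar V].$$
Exactly as in \eqref{eq:mean}, the expected cross term in $[U_j,\partial_mU_l]$ is $-2\delta_{jl}\Cas\tilde R_m$. That in $[U_j,2\partial_jU_i-\partial_iU_j]$ is therefore $2(d-2)\Cas\tilde R_i=R_i$.

The counterterm is thus $C_\lambda A-R$. Since $f-R=\bar\xi$, we conclude that
$$\partial_tA_\lambda=\cY(A_\lambda)+C_\lambda A_\lambda+\bar\xi+X_\lambda .$$
This proves (ii) and the theorem. \qed

\section{Extension to the $\Phi^4$ model}\label{s:phi}

Let $d\geq4$, and consider the scalar equation
\begin{equation}\label{eq:phi}
\partial_tu=\Delta u-u^3+\xi .
\end{equation}
Dong and Yamazaki \cite{DY26} proved that, without noise, weak solutions in $L^3_{t,x}$ are unique. They concluded that non-uniqueness for \eqref{eq:phi} is unlikely to be obtained by convex integration. We show that the method does apply just below $L^3$.

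For $u\in C(I;L^2_{\rm loc})$, the function $P(u)=u\,\tau_yu\,\tau_zu$ is locally integrable in $(x,y,z)$. In the definition of a solution we now require that it agree with a continuous function of $t\in I$ and $|y|,|z|\leq1$, with values in distributions in $x$. We define $u^3$ as its value at $y=z=0$. Then $(\rho_\eps*u)^3\to u^3$ for every mollifier, and $u^3$ is the usual cube if $u\in L^3_{\rm loc}$. In the definition of covariance, $\Ad G$ is replaced by the symmetry $u\mapsto-u$.

\begin{theorem}\label{t:phi}
Let $d\geq4$.
\begin{enumerate}
\item For every continuous $u_0$, equation \eqref{eq:phi} has solutions with $u(0)=u_0$ which belong to $C([0,\infty);L^p_{\rm loc})$ for all $p<3$, and they have infinitely many different laws. With the same regularity on $\R$, there are infinitely many non-Gaussian covariant solutions of finite range with different laws.
\item Any solution lies in $C(I;L^3_{\rm loc})$ with probability zero.
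\item Theorem~\ref{t:univ} holds for \eqref{eq:phi}, with $C_n\in\R$.
\end{enumerate}
\end{theorem}

In particular, admissible approximations of the $\Phi^4_4$ dynamics have non-Gaussian limits. This contrasts with the triviality of the scaling limits of the lattice measure \cite{ADC21}.

\begin{proof}
(1) Put $\cY(u)=\Delta u-u^3$, and include $|z|\leq1$ in the supremum defining $\|\cdot\|_k$. We claim that Proposition~\ref{p:it} holds with \eqref{eq:it1} replaced by
$$\E\sup_{|t|\leq k}\|w(t)\|_{L^p(\BB_k)}\leq\eps,\qquad p=3-1/k.$$
As before we may assume that $q$ is tame. Mollifying its cube root, we may even assume that $q=-b^3$ with $b$ tame.

Let $V=V_{\lambda,\mu}$ be the scalar version of \eqref{eq:V}, with $\mu$ as in Section~\ref{s:it}. This field is stationary, continuous and not constant, so the support of its one-point law contains an interval. Hence there are smooth even functions $\theta\geq0$ with $\E\theta(V)^3=1$ and with $\mathbf P(\theta(V)>0)$ arbitrarily small. By H\"older's inequality we can arrange that $\E\theta(V)^p\leq\sigma^p$ for any given $\sigma>0$. Set
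$$w=b\,\theta(V).$$
We let first $\lambda\to\infty$ and then $\sigma\to0$.

By Lemma~\ref{l:avg}, $\sup_{|t|\leq k}\|w(t)\|_{L^p(\BB_{k+1})}^p$ is at most $O(\sigma^p)$ plus a term which is bounded uniformly in $\lambda$ and tends to zero in probability. So $\Delta w$ and all mixed terms in $P(u+w)-P(u)$ are negligible in $\|\cdot\|_k$. The same lemma shows that $\partial_tw$ is negligible, since $\E\,\partial_t\theta(V)=0$ and $\E\theta(V)\leq\sigma$. It also allows us to replace $P(w)$ by $m(y,z)\,b\,\tau_yb\,\tau_zb$, where
$$m(y,z)=\E\big[\theta(V)\,\tau_y\theta(V)\,\tau_z\theta(V)\big]\in[0,1],\qquad m(0,0)=1.$$
If $|y|$ or $|z|$ exceeds $8/\lambda$, then one of the three factors is independent of the other two, so $m\leq\sigma^3$. Hence $P(u+w)-P(u)$ equals $m(y,z)\,b^3$ up to a negligible error. This gives \eqref{eq:it2} and \eqref{eq:it3}, and the claim follows.

In the iteration of Section~\ref{s:lim}, the fields $v_n$ now converge almost surely in $C(\bar I;L^p_{\rm loc})$ for all $p<3$. The tested products $P(B+v_n)$ converge uniformly in $y,z$ and locally uniformly in $t\in I$. Their limit agrees with $P(B+v)$, by convergence in $L^1_{\rm loc}$ in the variables $(x,y,z)$. We conclude as in Sections~\ref{s:ex} and~\ref{s:stat}, using the law of $\la u(t),\varphi\ra$ in place of Wilson loops and point values.

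(2) On the event in question, $W(t)-W(s)=\Delta g_1+g_2$ with $g_1,g_2\in L^1_{\rm loc}$. Since $d\geq4$, it follows that $\eps^{d/2}\rho_\eps*(W(t)-W(s))\to0$ in $L^1(\BB_1)$. But this is a stationary Gaussian field with fixed variance and range of dependence $O(\eps)$. Its norm in $L^1(\BB_1)$ therefore converges in probability to a positive constant.

(3) We repeat Section~\ref{s:univ} with $\cN(u)=-u^3$, the same $\zeta$, and
$$\eta=a_\lambda^{-1}\lambda^{2\kappa-4}(\partial_t-\Delta)\Delta(V^2),\qquad X_\lambda=\zeta+R\eta.$$
Here
$$a_\lambda=-3\lambda^{-2}\,\E\big[\bar V^2\,\Delta(V^2+\cK_0*V^2)\big]\longrightarrow3\,\E|\nabla(V_{1,1}^2)|^2>0.$$
The estimates for $\eta$ hold with $2\kappa$ in place of $\kappa$. Thus (i) holds with $H^{-3\kappa}$, and we take $\kappa_1<\kappa$ and $2\kappa<\kappa_2<3\kappa_1$. Bounded covariant fields are now centered by the sign symmetry.

Formula \eqref{eq:deg} is unchanged. By the sign and reflection symmetries, the trees without $\eta$ contribute $C_\lambda u$. Apart from $\eta$ itself, the only tree of negative degree containing $\eta$ is one cubic node with the leaves $\zeta,\zeta,\eta$. It contributes
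$$3R\,\E\big[(\cK*\zeta)^2\,\cK*\eta\big]=-R .$$
The rest of the proof is the same.
\end{proof}

\begin{thebibliography}{BCHZ26}

\bibitem[ABGN25]{ABGN25} E. Ashkarian, A. Bhargava, N. Gismondi, M. Novack, Intermittent singular solutions of the stationary 2D Navier--Stokes equations in sharp Sobolev spaces, preprint, 2025.

\bibitem[ADC21]{ADC21} M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, Ann. of Math. 194 (2021).

\bibitem[BCCH21]{BCCH21} Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer, Renormalising SPDEs in regularity structures, J. Eur. Math. Soc. 23 (2021).

\bibitem[BCHZ26]{BCHZ26} B. Bringmann, S. Cao, M. Hairer, W. Zhao, Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation, arXiv:2611.03640.

\bibitem[BH23]{BH23} I. Bailleul, M. Hoshino, Random models on regularity-integrability structures, arXiv:2310.10202.

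\bibitem[BHZ19]{BHZ19} Y. Bruned, M. Hairer, L. Zambotti, Algebraic renormalisation of regularity structures, Invent. Math. 215 (2019).

\bibitem[BV19]{BV19} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, Ann. of Math. 189 (2019).

\bibitem[CCHS22]{CCHS22} A. Chandra, I. Chevyrev, M. Hairer, H. Shen, Langevin dynamic for the 2D Yang--Mills measure, Publ. Math. IH\'ES 136 (2022).

\bibitem[CCHS24]{CCHS24} A. Chandra, I. Chevyrev, M. Hairer, H. Shen, Stochastic quantisation of Yang--Mills--Higgs in 3D, Invent. Math. 237 (2024).

\bibitem[CF18]{CF18} K. Chouk, P. Friz, Support theorem for a singular SPDE: the case of gPAM, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018).

\bibitem[Che22]{Che22} I. Chevyrev, Norm inflation for a non-linear heat equation with Gaussian initial conditions, arXiv:2205.14350.

\bibitem[Chr05]{Chr05} M. Christ, Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation, arXiv:math/0503366.

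\bibitem[CS23]{CS23} I. Chevyrev, H. Shen, Invariant measure and universality of the 2D Yang--Mills Langevin dynamic, arXiv:2302.12160.

\bibitem[CSZ23]{CSZ23} F. Caravenna, R. Sun, N. Zygouras, The critical 2d stochastic heat flow, Invent. Math. 233 (2023).

\bibitem[DS09]{DS09} C. De Lellis, L. Sz\'ekelyhidi, The Euler equations as a differential inclusion, Ann. of Math. 170 (2009).

\bibitem[DS26]{DS26} Y. Deng, H. Shen, The four-dimensional Anderson model: a case study for critical SPDEs, arXiv:2607.10105.

\bibitem[DY26]{DY26} H. Dong, K. Yamazaki, Remarks on the convex integration technique applied to singular stochastic partial differential equations, arXiv:2601.09990.

\bibitem[GIP15]{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, Forum Math. Pi 3 (2015).

\bibitem[GJ13]{GJ13} M. Gubinelli, M. Jara, Regularization by noise and stochastic Burgers equations, Stoch. Partial Differ. Equ. Anal. Comput. 1 (2013).

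\bibitem[Hai14]{Hai14} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014).

\bibitem[HLZZ23]{HLZZ23} M. Hofmanov\'a, X. Luo, R. Zhu, X. Zhu, Surface quasi-geostrophic equation perturbed by derivatives of space-time white noise, arXiv:2308.14358.

\bibitem[HS22]{HS22} M. Hairer, P. Sch\"onbauer, The support of singular stochastic partial differential equations, Forum Math. Pi 10 (2022).

\bibitem[HS24]{HS24} M. Hairer, R. Steele, The BPHZ theorem for regularity structures via the spectral gap inequality, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem[HZZ21]{HZZ21} M. Hofmanov\'a, R. Zhu, X. Zhu, Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise, arXiv:2112.14093.

\bibitem[HZZ22]{HZZ22} M. Hofmanov\'a, R. Zhu, X. Zhu, A class of supercritical/critical singular stochastic PDEs: existence, non-uniqueness, non-Gaussianity, non-unique ergodicity, arXiv:2205.13378.

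\bibitem[JW06]{JW06} A. Jaffe, E. Witten, Quantum Yang--Mills theory, in: The Millennium Prize Problems, Clay Math. Inst., 2006.

\bibitem[LOTT24]{LOTT24} P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, Invent. Math. 237 (2024).

\bibitem[Pen26]{Pen26} Q. Peng, Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schr\"odinger equation, arXiv:2608.07866.

\bibitem[PW81]{PW81} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24 (1981).

\bibitem[QZ26]{QZ26} P. Qu, M. Zhang, Sharp non-uniqueness of weak solutions to the semilinear wave equation, arXiv:2609.15442.

\bibitem[Rad26]{Rad26} A. F. Radu, Non-unique singular solutions for KP and modified KP equations on $\T^2$ and $\R^2$, arXiv:2608.20972.

\bibitem[RV93]{RV93} F. Russo, P. Vallois, Forward, backward and symmetric stochastic integration, Probab. Theory Related Fields 97 (1993).

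\end{thebibliography}

\end{document}
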